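# The Potts Model on Random Maps of Arbitrary Genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotic partition function of the self-dual $q$-state Potts model on random maps of every fixed genus $g\ge1$, for all real $q>0$. For $q<4$ this proves the linear dependence of the string exponent on the genus predicted by Liouville theory. At $q=4$ there are logarithmic corrections, and for $q>4$ the exponents are those of branched polymers. All constants are explicit and positive, and they yield the limiting law of the way in which the clusters wrap the handles. On the torus the constant equals Polyakov's integral of the Potts modular invariant. For three states, the constants in all higher genera are those of the $D_4$ singularity.

## 1 Overview

A *map* of genus $g$ is a graph drawn on the closed oriented surface with $g$ handles so that every face is a disc. Sums over large maps are the lattice version of two-dimensional quantum gravity, and $g$ is the order in string perturbation theory. The continuum theory predicts that the critical exponent of such a sum is linear in $g$, with a slope fixed by the matter on the surface [1].

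For the Potts model, placed on random maps by Kazakov [2], the sphere is now well understood. It has been solved by matrix integrals and functional equations [3–7] and by bijections [8, 9], and recent preprints establish its geometric scaling limits [10]. Atkin, Niedner and Wheater [11] computed a family of its disc amplitudes. They asked how to go beyond the planar limit and what happens for $q>4$. They also expected the three-state model to describe the $(A_4,D_4)$ minimal model coupled to gravity.

Here we solve the self-dual model on general maps in every genus. Let $Z_{g,N}$ be its partition function on rooted maps of genus $g$ with $N$ edges. We prove that for all $q>0$ and $g\ge1$, as $N\to\infty$,

$$
Z_{g,N}\sim T_g(q)\,(16+8\sqrt q)^N\times
\begin{cases}N^{(2-\gamma_s)(g-1)},&q<4,\\ (N\log N)^{2(g-1)},&q=4,\\ N^{3(g-1)/2},&q>4.\end{cases}\tag{1}
$$

Here $\gamma_s=-\nu/(1-\nu)$ with $\sqrt q=2\cos\pi\nu$, and $T_g(q)>0$ is explicit. We also find the limiting law of the topology of the clusters. For $q\le4$ every topological type survives with positive probability. For $q>4$ no cluster carries a handle, and the surface becomes a trivalent network of long tubes.

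To our knowledge, (1) was known only for $q=1$, where it is the theorem of Bender and Canfield [12], and in the limiting case of spanning trees [13]. For the Ising model on four-valent maps, the double scaling limit is treated in [14].

The closest earlier work concerns loop models. Kostov derived, at a physical level of rigour, Feynman rules for the scaling limit of height models in all genera [15], and our constants for $q\le4$ take the form of his diagrams. Borot, Eynard and Orantin established topological recursion for the $O(n)$ model and its relatives [16, 17], and the critical scaling of its free energies is studied in [16]. Borot and Garcia-Failde decomposed configurations by their nesting graph and found the critical behaviour of the resulting series for $0<n<2$ [18]. We use the same decomposition.

To reach (1) we must show that the leading singularity does not cancel and that no other singularity competes with it. We must also treat $q\ge4$, and account for the difference between Potts and loop weights in positive genus. A product formula for the distance to the critical point, valid for all $q$, lets us handle the three regimes together.

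Section 2 defines the model. Section 3 gives the exact solution in each genus. The main results are Theorem 4.1 and Corollary 4.2 in Section 4. Section 5 compares them with conformal field theory on the torus and identifies the cases $q=1,2,3$ with the singularities $A_2,A_3,D_4$. Section 6 discusses what remains open.

## 2 Definition of the model

Put $n=\sqrt q$. A *configuration* is a map with vertex set $V$ together with a subset $S$ of its edges. Its weight is

$$
n^{2k(S)+|S|-|V|},\tag{2}
$$

where $k(S)$ is the number of components of $(V,S)$. For integer $q$, the sum over $S$ is $n^{-|V|}\sum_{\sigma}\prod_{\langle ij\rangle}(1+n\delta_{\sigma_i\sigma_j})$, the self-dual Potts partition function [7, 9]. Let $Z_{g,N}$ be the total weight of rooted configurations of genus $g$ with $N$ edges. Then

$$
F_g(t)=\sum_{N\ge1}\frac{Z_{g,N}}{2N}\,t^N
$$

counts unrooted configurations, each divided by its number of automorphisms.

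The boundary of a thin neighbourhood of $(V,S)$ consists of $\ell$ disjoint *loops*. They cut the surface into regions, each of which is a thickened primal or dual cluster. We call primal and dual the two *colours*. By Euler's formula, (2) equals $n^{\ell}q^{g_+}$, where $g_+$ is the total genus of the primal regions.

Now cut only along the non-contractible loops. Each resulting piece is a single region with some discs attached, and we give it the colour of that region.

For $g\ge2$, the *type* of a configuration is the following graph $G$.

- Its vertices are the pieces that are not annuli, labelled by genus $h_v$ and colour.
- Its edges are the maximal families of parallel loops, labelled by their size $m_\varepsilon\ge1$.

Thus $G$ is a connected stable graph of genus $g$, meaning that $2h_v-2+\deg v>0$ and $\sum_vh_v+b_1(G)=g$. The ends of an edge have different colours exactly when $m_\varepsilon$ is odd. For $g=1$ the types are a primal torus, a dual torus, and $2j$ parallel loops with $j\ge1$. We write $F_G$ for the contribution of type $G$ to $F_g$.

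We will express $F_G$ through ordinary maps. Given face weights $g_j$, let $\langle\lambda^{l_1},\dots,\lambda^{l_k}\rangle_h$ be the generating function of maps of genus $h$ with $k$ labelled, rooted boundary faces of degrees $l_i$, in which every other face of degree $j$ has weight $g_j$. We extend the bracket multilinearly. Degree zero occurs only for the single vertex, so $\langle1\rangle_0=1$ and all other brackets vanish on constants.

**Lemma 2.1.** *Choose the face weights so that, as power series in $\sqrt t$,*

$$
g_k=n\sum_{l\ge0}\binom{k+l-1}{l}t^{(k+l)/2}w_l,\qquad w_l=\langle\lambda^l\rangle_0,
$$

*and put $\mathcal K(\lambda,\lambda')=-n\log(1-\sqrt t(\lambda+\lambda'))$ and $\mathcal C=\langle\cdot,\cdot\rangle_0$. For $g\ge2$, place a bracket $\langle\cdots\rangle_{h_v}$ at each vertex of $G$ and the kernel $\mathcal K(\mathcal{CK})^{m_\varepsilon-1}$ on each edge. Then $F_G$ is the resulting contraction multiplied by $q^{g_+}/|\mathrm{Aut}\,G|$. On the torus, type by type,*

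$$
F_1=(q+1)\langle\ \rangle_1+\sum_{j\ge1}\frac1{2j}\operatorname{Tr}(\mathcal{CK})^{2j}.\tag{3}
$$

*Proof.* As in [7], join a point in each face of the map to all corners of that face. This gives one quadrangle per edge. Split it along its primal diagonal if the edge is in $S$, and along its dual diagonal otherwise. Each triangle then has weight $\sqrt t$.

Each loop runs through a ring of $k+l\ge1$ triangles. The ring joins a face of degree $k$ of a primal cluster to a face of degree $l$ of a dual cluster. Conversely, every connected gluing of clusters along such rings is a configuration. When both faces are counted as rooted, the weight of a ring is $\frac n{k+l}\binom{k+l}{k}t^{(k+l)/2}$, which is the corresponding coefficient of $\mathcal K$.

In positive genus the outermost contractible loops bound disjoint discs. Summing over the ring and the planar contents of one such disc gives $g_k$, for either colour. What remains is one bracket per piece and one factor $\mathcal K$ per non-contractible loop. We label the faces along these loops and divide by the number of relabellings preserving the type. This number is $|\mathrm{Aut}\,G|$, or $2j$ for a two-coloured cycle of length $2j$. ∎

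All these series converge for small $t$, because the number of maps of fixed genus grows at most exponentially.

## 3 Genus expansion

We first give the planar solution, which fixes the face weights, and then evaluate the contractions of Lemma 2.1. Throughout we use the variable $\xi=\frac12-\sqrt t\,\lambda$, in which $\mathcal K=-n\log(\xi+\xi')$.

### 3.1 Planar solution

Write $n=2\cos2\beta$. For $n\le2$ take $\beta\in[0,\pi/4)$ and $L_c=0$. For $n>2$ put $n=2\cosh L_c$ with $L_c>0$, and take $\beta=\mathrm iL_c/2$. Let $\vartheta_j(u)$ be the Jacobi theta functions of nome $\mathrm e^{-L/2}$ [19], and abbreviate $\vartheta_j=\vartheta_j(0)$. Define

$$
D=\sum_{m\in\mathbb Z}\frac{2+n}{2\cosh mL+n},\qquad
\Omega=\frac1D\prod_{m\ge1}\tanh^2\frac{mL}2\;\frac{2\cosh mL-n}{2\cosh mL+n},\tag{4}
$$

$$
t=t_c(1-\Omega^2),\qquad t_c=\frac1{8(n+2)},\qquad
\xi(u)=\frac{\vartheta_3\vartheta_4}{2D}\,\frac{\vartheta_4(u)}{\vartheta_3(u)}.\tag{5}
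$$

As $u$ runs from $0$ to $\pi/2$, $\xi(u)$ increases from some $a>0$ to some $b$. On $[a,b]$ define

$$
\pi\rho(\xi(u))=\frac{\vartheta_2\vartheta_3\vartheta_4}{8tD\,\vartheta_2(\beta)}\;
\frac{\vartheta_4(u+\beta)-\vartheta_4(u-\beta)}{\sin\beta\;\vartheta_3(u)},\tag{6}
$$

taking the limit when $\beta=0$.

**Proposition 3.1.** *The map $L\mapsto t$ is a decreasing analytic diffeomorphism from $(L_c,\infty)$ onto $(0,t_c)$. For small $t$ we have $w_l=\int\lambda^l\rho(\xi)\,\mathrm d\xi$. Whenever $L>0$ and $L\ge L_c$, the density $\rho$ vanishes exactly like a square root at both $a$ and $b$.*

The proof is in Appendix A. It follows the elliptic method of [3, 4, 6, 7].

### 3.2 Sum over stable graphs

Near an endpoint $e\in\{a,b\}$, use the coordinate $r\ge0$ with $|\xi/e-1|=r^2/2$. If a measure $\sigma$ equals $\upsilon(r)\,\mathrm dr/\pi$ there, with $\upsilon$ even and analytic, put

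$$
[\sigma]_{e,d}=(-1)^d(2d-1)!!\,[r^{2d}]\upsilon,\qquad (-1)!!=1 .
$$

By Proposition 3.1, $y_e=-[\rho]_{e,1}$ is nonzero. With $\psi_i$ the cotangent classes on the moduli space of stable curves, define the vertex weights

$$
V^e_h(d_1,\dots,d_k)=\sum_{j\ge0}\frac{y_e^{2-2h-k-j}}{j!}\int_{\overline{\mathcal M}_{h,k+j}}\prod_{i\le k}\psi_i^{d_i}\prod_{i>k}\Big(\sum_{d\ge2}[\rho]_{e,d}\,\psi_i^d\Big).\tag{7}
$$

The sum is finite for dimensional reasons. For $k\ge1$ put

$$
\sigma_k=\frac4\pi\cos(2ku)\,\mathrm du,\qquad p_k=\frac{kL}\pi,\qquad \zeta(p)=\frac n{2\cosh\pi p},
$$

and for $m\ge1$ define the edge weights

$$
E^m_{e,d;e',d'}=\sum_{k\ge1}\frac k4\tanh(kL)\,\zeta(p_k)^m\,[\sigma_k]_{e,d}\,[\sigma_k]_{e',d'}.\tag{8}
$$

We also need edges with $m=0$. Their weights are the Taylor coefficients, normalised as in [22], of the regular part of the Bergman kernel of the interval. By affine invariance they have the form

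$$
E^0_{e,d;e',d'}=\mathrm{const}\cdot\Big(\frac e{b-a}\Big)^{d+1/2}\Big(\frac{e'}{b-a}\Big)^{d'+1/2},\tag{9}
$$

with numerical constants whose values will not matter.

A *refined graph* $H$ is defined like a type, except that $m_\varepsilon=0$ is allowed and each vertex also carries an endpoint $e$. Contracting the edges with $m_\varepsilon=0$, while preserving the total genus, turns $H$ into a type.

**Proposition 3.2.** *For $g\ge2$ and $0<t<t_c$,*

$$
F_G=q^{g_+}\sum_{H\to G}\frac1{|\mathrm{Aut}\,H|}\sum_{d}\ \prod_{\rm vertices}V\prod_{\rm edges}E,\tag{10}
$$

*where $H$ runs over the refined graphs contracting to $G$ and $d$ assigns a non-negative integer to each half-edge. If $G$ has no edges, this holds up to an additive constant. On the torus,*

$$
F_1=-\frac{q+1}{24}\log\frac{y_ay_b(b-a)^3}{(ab)^{3/2}}+\sum_{j\ge1}\frac1{2j}\sum_{k\ge1}\zeta(p_k)^{2j}+\mathrm{const}.\tag{11}
$$

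*If $\chi(G)\ge0$ grows at most polynomially in the multiplicities, the series $\sum_G\chi(G)F_G$ converges for $|t|<t_c$.*

The proof uses two lemmas. The first is the known solution for ordinary maps. It combines topological recursion [20, Ch. 3] with its expression through intersection numbers [21, 22] and the genus one formula of [23]. Those results concern polynomial potentials. They apply here order by order, since $g_k=O(t^{k/2})$.

**Lemma 3.3** ([20–23]). *Let $t$ be small, and let the arguments of the brackets be holomorphic near $[a,b]$.*

1. *We have $\langle f,f'\rangle_0=\int f'\,\mathrm d(\mathcal Cf)$, where $\mathcal Cf$ is the measure of mass zero such that $-2\int\log|\xi-\xi'|\,\mathcal Cf(\mathrm d\xi')-f(\xi)$ is constant on $[a,b]$.*
2. *For $2h-2+k>0$, the bracket $\langle f_1,\dots,f_k\rangle_h$ is a sum over connected stable graphs of genus $h$ with $k$ labelled legs, each divided by its number of automorphisms. Vertices carry an endpoint and have weight (7), edges have weight (9), and the $i$th leg has weight $[\mathcal Cf_i]_{e,d}$. For $k=0$ this holds up to an additive constant.*
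3. *Up to a constant, $\langle\ \rangle_1=-\frac1{24}\log\big(y_ay_b(b-a)^3(ab)^{-3/2}\big)$.*

**Lemma 3.4.** *We have $\mathcal C\cos2ku=\frac k4\tanh(kL)\,\sigma_k$. Modulo functions of one variable,*

$$
\mathcal K=\sum_{k\ge1}\frac{2n}{k\sinh kL}\cos2ku\,\cos2ku'.
$$

*Proof.* The function $\xi$ maps the cylinder $0<\operatorname{Im}u<L/2$, with $u$ taken modulo $\pi$, conformally onto the sphere slit along $[a,b]$ and $[-b,-a]$. It satisfies $\xi(u+\mathrm iL/2)=-\xi(u)$.

The potential $-\int\log|\xi-\xi'|\,\sigma_k(\mathrm d\xi')$ is bounded, harmonic off $[a,b]$, and invariant under complex conjugation. Its derivative in $\operatorname{Im}u$ is therefore $0$ on the upper boundary of the cylinder and $-4\cos2ku$ on the lower one. Up to a constant it equals

$$
\frac2k\,\cos(2k\operatorname{Re}u)\,\frac{\cosh k(L-2\operatorname{Im}u)}{\sinh kL}.
$$

Its values on the lower boundary give the first claim. Its values on the upper boundary give the second, because $\int\cos2ku\,\mathrm d\sigma_l=\delta_{kl}$. ∎

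*Proof of Proposition 3.2.* Let $t$ be small. By Lemma 3.4, $\mathcal{CK}$ has eigenvalues $\zeta(p_k)$, and

$$
\mathcal K(\mathcal{CK})^{m-1}=\sum_k\frac4k\coth(kL)\,\zeta(p_k)^m\cos2ku\,\cos2ku'.
$$

The series converges uniformly in a complex neighbourhood of $[a,b]^2$, and the omitted functions of one variable are annihilated by the brackets. Applying the leg weight of Lemma 3.3 in both variables gives (8). Substituting Lemma 3.3 into Lemma 2.1 now yields (10) and (11).

Both right-hand sides are analytic in $L>L_c$, since there $y_e\ne0$ and $\zeta(p_k)\le\zeta(p_1)<1$. The same holds after summation against $\chi$. By Proposition 3.1 these series continue analytically along $(0,t_c)$. Their coefficients are non-negative, so by Pringsheim's theorem they converge for $|t|<t_c$. The formulas then extend to all of $(0,t_c)$. ∎

## 4 Critical behaviour

For $q\le4$ write

$$
n=2\cos\pi\nu,\qquad 0\le\nu<\tfrac12,\qquad \kappa=1-\nu,\qquad \delta=\tfrac12-\nu .
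$$

Thus $\beta=\pi\nu/2$, and our $\nu$ is half that of [11]. Introduce the formal series

$$
R_\mu(z)=\sum_{d\ge0}R_{\mu,d}\,z^d,\qquad R_{\mu,d}=\frac1{2^dd!}\prod_{j=1}^d\Big(\big(j-\tfrac12\big)^2-\mu^2\Big),
$$

and the polynomials

$$
\mathcal V_h(p_1,\dots,p_k)=\sum_{j\ge0}\frac1{j!}\int_{\overline{\mathcal M}_{h,k+j}}\prod_{i\le k}R_{\mathrm ip_i}(\psi_i)\prod_{i>k}\psi_i\big(1-R_\kappa(\psi_i)\big).
$$

For a type $G$ of genus $g\ge2$ put

$$
f_G=\frac{q^{g_+}}{|\mathrm{Aut}\,G|}\int_{p_\varepsilon>0}\ \prod_v\mathcal V_{h_v}\ \prod_\varepsilon p_\varepsilon\tanh(\pi p_\varepsilon)\,\zeta(p_\varepsilon)^{m_\varepsilon}\,\mathrm dp_\varepsilon,\qquad f_g=\sum_Gf_G.\tag{12}
$$

Each $\mathcal V_{h_v}$ is evaluated at the variables $p_\varepsilon$ of the half-edges at $v$. For $q>4$, let $f_g$ instead be the sum of $1/|\mathrm{Aut}|$ over connected trivalent graphs with $2g-2$ vertices. Finally set

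$$
(\alpha,A)=\begin{cases}
\Big(1+\dfrac1\kappa,\ \Big(\dfrac{\nu^2}{32\kappa\sin\beta}\Big)^2\Big(\dfrac2\nu\Big)^{2\alpha}\Big),&q<4,\\[2mm]
\Big(2,\ \dfrac1{16\pi^2}\Big),&q=4,\\[2mm]
\Big(\dfrac32,\ \dfrac1{2(n-2)}\displaystyle\prod_{m\ge1}\coth^4\frac{mL_c}2\Big),&q>4.
\end{cases}
$$

For $q<4$ we have $\alpha=2-\gamma_s$.

**Theorem 4.1.** *For every $q>0$ and $g\ge2$ we have $0<f_g<\infty$ and*

$$
Z_{g,N}\sim\frac{2f_gA^{g-1}}{\Gamma(\alpha(g-1))}\;t_c^{-N}N^{\alpha(g-1)},\tag{13}
$$

*with an additional factor $(\log N)^{2g-2}$ when $q=4$. On the torus $Z_{1,N}\sim T_1t_c^{-N}$, where*

$$
T_1=\frac{\delta(q+1+12\delta)}{24\kappa}\quad(q\le4),\qquad T_1=\frac12\quad(q>4).\tag{14}
$$

**Corollary 4.2.** *Sample a configuration of genus $g$ with $N$ edges according to (2), and let $N\to\infty$.*

1. *For $q\le4$ and $g\ge2$, the probability of type $G$ tends to $f_G/f_g>0$.*
2. *For $q\le4$ and $g=1$, the probabilities of a primal torus, a dual torus and non-contractible loops converge to limits in the ratio $q:1:12\delta$.*
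3. *For $q>4$ and $g\ge2$, with probability tending to one the type is trivalent and all $h_v$ vanish. Each trivalent graph has limiting probability proportional to $1/|\mathrm{Aut}|$. The vector $(m_\varepsilon/\sqrt N)$, with the edges in uniformly random order, converges in law. Its limiting density on $\mathbb R_+^{3g-3}$ is proportional to $(\sum x_\varepsilon)\exp(-B(\sum x_\varepsilon)^2)$ for some $B=B(q)>0$.*

The last law is also that of the edge lengths in the core of a critical random graph component [24]. We need two more lemmas. One excludes competing singularities, and the other describes the planar solution near $t_c$.

**Lemma 4.3.** *Every series $F=\sum_G\chi(G)F_G$ as in Proposition 3.2 continues analytically to each point $t\ne t_c$ of the circle $|t|=t_c$.*

*Proof.* A map of positive genus arises uniquely from a core by inserting a rooted planar map, possibly a single vertex, into each corner. The core is obtained by collapsing the maximal contractible 2-cycles of the associated quadrangulation [25]. Inserting a planar configuration with $\ell$ loops adds $\ell-1$ contractible loops and preserves the type.

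Let $M(t)=\sum n^{\ell-1}t^N$, summed over rooted planar configurations. The decomposition above and Tutte's block decomposition [26] give

$$
F(t)=\widehat F(tM^2),\qquad M=\widehat M(tM^2).
$$

Both $\widehat F$ and $\widehat M(y)=1+2(1+n)y+\cdots$ have non-negative coefficients.

The first identity, applied to $F_g$, shows that $M$ converges for $t<t_c$. The second gives $M\ge2tM^2$, so $M(t_c)<\infty$. Hence $\widehat F$ and $\widehat M$ converge for $|y|<t_cM(t_c)^2$. Differentiating the second identity shows that $2tM\widehat M'(tM^2)<1$ on $(0,t_c)$.

Now let $|t|=t_c$ with $t\ne t_c$. Then $|M(t)|<M(t_c)$, since the first two coefficients of $M$ are positive. So $\widehat F$ and $\widehat M$ are analytic at $tM^2$, and $|2tM\widehat M'(tM^2)|<1$. The implicit function theorem continues $M$ through $t$, and $F$ with it. ∎

**Lemma 4.4.** *Let $q\le4$, and put $\Lambda=\pi^2/L$ and $u=Ls/2\pi$. As $\Lambda\to\infty$ in the sector $|\arg\Lambda|\le\pi/8$, uniformly for complex $|s|\le1$,*

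$$
\frac{\xi(u)}a\to\cosh s,\qquad \frac{\pi a\,\rho(\xi(u))}{Y}\to\frac{\sinh\kappa s}\kappa,
$$

$$
\frac{\xi(\frac\pi2-u)}b\to\frac1{\cosh s},\qquad \pi\rho\big(\xi(\tfrac\pi2-u)\big)\to\frac{8\cos\beta\,\sinh\nu s}{\nu\cosh s}.
$$

*Moreover $b\to\tan\beta/(2\nu)$ and $a\sim4b\,\mathrm e^{-\Lambda}$. At $\nu=0$ these expressions are read as limits. The scale $Y$ and the behaviour of $\Omega$ are*

$$
Y=\frac{32\kappa\sin\beta}{\nu^2}\,\mathrm e^{-(1+\kappa)\Lambda},\qquad \Omega\sim\frac2\nu\,\mathrm e^{-\kappa\Lambda}\qquad(q<4),
$$

$$
Y=32\pi\Lambda\,\mathrm e^{-2\Lambda},\qquad\Omega\sim4\Lambda\,\mathrm e^{-\Lambda}\qquad(q=4).
$$

The proof is in Appendix B.

*Proof of Theorem 4.1 and Corollary 4.2.* We continue each series to a neighbourhood of $t_c$ slit along $[t_c,\infty)$ and find its leading behaviour there. By Lemma 4.3, the transfer theorem [27, Ch. VI] then applies. It says that for $c>0$ the behaviour $(1-t/t_c)^{-c}\log^j\frac1{1-t/t_c}$ gives coefficients asymptotic to $t_c^{-N}N^{c-1}(\log N)^j/\Gamma(c)$.

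*Step 1: positivity for $q\le4$.* All $R_{\mathrm ip,d}$ are positive for real $p$. Since $\frac12<\kappa<\frac32$, we have $R_{\kappa,d}<0$ for every $d\ge1$. Top-degree integrals of $\psi$ classes are positive. Hence $\mathcal V_h>0$ and $f_G>0$.

The function $|p\tanh\pi p|\,|\zeta|/(1-|\zeta|)$ is bounded and decays exponentially in the sector $|\arg p|\le\pi/8$. This includes $q=4$, because $|\cosh(x+\mathrm iy)|^2\ge1+x^2-y^2$. In particular $f_g<\infty$.

*Step 2: local continuation for $q\le4$.* By Lemma 4.4 and Cauchy's estimate, $\mathrm d\log\Omega/\mathrm d\Lambda\to-\kappa$ on every horizontal half-strip. So $\Omega^2=1-t/t_c$ defines $\Lambda$ as a holomorphic function on a slit neighbourhood of $t_c$. There $\operatorname{Im}\Lambda$ is bounded, $\operatorname{Re}\Lambda\to\infty$ as $t\to t_c$, and

$$
\frac{\mathrm d\Lambda}{\mathrm dt}\sim\frac1{2\kappa(t_c-t)},\qquad Y^{-2}\sim A\,(1-t/t_c)^{-\alpha}.\tag{15}
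$$

When $q=4$ the second relation has an additional factor $\log^2(1-t/t_c)$.

*Step 3: $q\le4$ and $g\ge2$.* At the endpoint $a$, Lemma 4.4 gives $r\to2\sinh(s/2)$. In this limit

$$
\cos(ps)\frac{\mathrm ds}{\mathrm dr}={}_2F_1\big(\tfrac12+\mathrm ip,\tfrac12-\mathrm ip;\tfrac12;-\tfrac{r^2}4\big)=\sum_d\frac{(-1)^dR_{\mathrm ip,d}}{(2d-1)!!}\,r^{2d}.\tag{16}
$$

Take $p=\mathrm i\kappa$ and integrate in $r$. Since $\mathrm d\xi=ar\,\mathrm dr$, we obtain $[\rho]_{a,d+1}/Y\to-R_{\kappa,d}$. Thus $y_a\sim Y$, and

$$
Y^{2h-2+k}\sum_dV^a_h(d_1,\dots,d_k)\prod_iR_{\mathrm ip_i,d_i}\longrightarrow\mathcal V_h(p_1,\dots,p_k),
$$

with convergence of each term. At the endpoint $b$, all $[\rho]_{b,d}$ converge and $y_b$ has a nonzero limit. The weights $V^b_h$ are therefore bounded.

Next, $[\sigma_k]_{e,d}=\pm\frac{2L}\pi P_{e,d}(p_k)$, with sign $+1$ at $a$ and $(-1)^k$ at $b$. Here $P_{e,d}$ is a polynomial of degree $2d$ whose coefficients converge by Lemma 4.4. By (16), $P_{a,d}(p)\to R_{\mathrm ip,d}$. So (8) becomes

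$$
E^m_{e,d;e',d'}=\frac L\pi\sum_{k\ge1}\pm\,p_k\tanh(\pi p_k)\,\zeta(p_k)^m\,P_{e,d}(p_k)P_{e',d'}(p_k).
$$

By Step 1 these weights are bounded, even after summation over $m$. For $e=e'=a$ the expression is a Riemann sum along a ray in the sector. Dominated convergence and rotation of the ray give

$$
E^m_{a,d;a,d'}\to\int_0^\infty p\tanh(\pi p)\,\zeta(p)^m\,R_{\mathrm ip,d}R_{\mathrm ip,d'}\,\mathrm dp .
$$

The same holds for the sums over even or odd $m\ge1$.

Multiply (10) by $Y^{2g-2}$, and note that $\sum_v(2h_v-2+\deg v)=2g-2$. A graph with a vertex at $b$ retains a positive power of $Y$, so its contribution tends to zero. A graph with all vertices at $a$ and an edge with $m=0$ also contributes zero in the limit, by (9) and $a\to0$. Only $H=G$ with all vertices at $a$ survives. Therefore

$$
F_G\sim f_G\,Y^{2-2g},\qquad F_g\sim f_g\,Y^{2-2g}.
$$

With (15) and $Z_{g,N}=2N[t^N]F_g$, this proves (13) for $q\le4$ and part 1 of the corollary.

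*Step 4: $q\le4$ and $g=1$.* By Lemma 4.4, the logarithm in (11) is $-\delta\Lambda+o(\Lambda)$. The double sum is a Riemann sum whose integrand has at worst a logarithmic singularity at $0$. Up to $o(\Lambda)$ it equals

$$
-\frac\Lambda{2\pi}\int_0^\infty\log\Big(1-\frac{\sin^2\pi\delta}{\cosh^2\pi p}\Big)\mathrm dp=\frac{\delta^2}2\Lambda,
$$

where the integral is evaluated by differentiating in $\delta$. The three classes of types thus contribute $\Lambda$ times $q\delta/24$, $\delta/24$ and $\delta^2/2$.

These estimates hold in a sector, so they may be differentiated in $\Lambda$. By (15), $2tF_1'(t)\sim T_1/(1-t/t_c)$, and likewise for each class. This proves (14) for $q\le4$ and part 2.

*Step 5: $q>4$.* By (4), $\Omega$ has a simple zero at $L_c$, so $L$ is analytic in $\sqrt{1-t/t_c}$. By Proposition 3.1, the weights (7) and (9) are analytic at $L_c$. When (8) is summed over $m$, only the mode $k=1$ becomes singular, with $1-\zeta(p_1)\sim\tanh(L_c)(L-L_c)$.

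On the torus, (11) gives $F_1=-\frac12\log(L-L_c)$ plus an analytic function of $L$. Hence $T_1=\frac12$.

For $g\ge2$, the sum of (8) over $m$ of either parity has polar part

$$
\frac{[\sigma_1]_{e,d}\,[\sigma_1]_{e',d'}}{8(L-L_c)}.
$$

A stable graph of genus $g$ has at most $3g-3$ edges, with equality exactly when it is trivalent with all $h_v=0$. Summing over the colour and the endpoint of such a vertex gives $2v$, where $v=\sum_e[\sigma_1]_{e,0}^3/y_e$. Hence

$$
F_g=f_g\Big(\frac{v^2\,\Omega'(L_c)^3}{128\,\Omega^3}\Big)^{g-1}+O(\Omega^{4-3g}).\tag{17}
$$

It remains to compute $v$. At $L=L_c$ the shift $\beta=\mathrm iL/2$ is a quasi-period. Thus $\vartheta_2(\beta)=\mathrm e^{L/2}\vartheta_2$, and $|\vartheta_j'(\beta)|=2\mathrm e^{L/2}\vartheta_j$ for $j=2,3,4$. At both endpoints $|\mathrm dr/\mathrm du|=\vartheta_2^2$, because $\vartheta_4''/\vartheta_4-\vartheta_3''/\vartheta_3=\vartheta_2^4$. From (5), (6) and (A.1) we get

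$$
D=2\coth\tfrac L2,\qquad (a,b)=\tfrac14\tanh\tfrac L2\;(\vartheta_4^2,\vartheta_3^2),\qquad \Omega'(L_c)=\tfrac14(\vartheta_3\vartheta_4)^2,
$$

$$
y_e=\frac{e^2}{t_c\,\vartheta_2^2\sinh(L/2)},\qquad [\sigma_1]_{a,0}=-[\sigma_1]_{b,0}=\frac4{\vartheta_2^2}.
$$

Using $\vartheta_3^4-\vartheta_4^4=\vartheta_2^4$, we find $v=32/\big((\vartheta_3\vartheta_4)^4\sinh\frac L2\big)\ne0$. The bracket in (17) is then $A\Omega^{-3}$. This proves (13) and the law of the underlying graph.

Finally, weight the edges by $\prod m_\varepsilon^{j_\varepsilon}$ and put $J=\sum j_\varepsilon$. The leading pole is multiplied by $(1-\zeta(p_1))^{-J}\prod j_\varepsilon!$. So the joint moments of $m_\varepsilon/\sqrt N$ tend to

$$
c^J\,\frac{\Gamma\big(\frac{3g-3}2\big)}{\Gamma\big(\frac{3g-3+J}2\big)}\prod_\varepsilon j_\varepsilon!
$$

for some $c=c(q)>0$. By the duplication formula these are the moments of the density in part 3, with $B=1/(4c^2)$. That density has Gaussian tails and is determined by its moments. ∎

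## 5 Case studies

### 5.1 $g=1$ – The torus

For $q\le4$, the Coulomb gas partition function of the Potts model on the flat torus of modulus $\tau=\tau_1+\mathrm i\tau_2$ is [28]

$$
\mathcal Z_q(\tau)=\frac{\sqrt\kappa}{\sqrt{\tau_2}\,|\eta(\tau)|^2}\sum_{m,m'\in\mathbb Z}\mathrm e^{-\pi\kappa|m\tau-m'|^2/\tau_2}\,c_{\gcd(m,m')},\qquad c_d=\cos2\pi\nu d+\frac{q-1}2(-1)^d,
$$

with $\gcd(0,0)=0$.

**Corollary 5.1.** *Let $\gamma=2\sqrt\kappa$ be the Liouville coupling. For $0<q\le4$,*

$$
T_1=\frac1{2\pi\gamma}\int\mathcal Z_q(\tau)\,\frac{|\eta(\tau)|^2}{\tau_2^{3/2}}\,\mathrm d^2\tau,
$$

*where the integral runs over a fundamental domain of the modular group.*

*Proof.* We unfold the integral as in [29]. The term $m=m'=0$ gives $\sqrt\kappa\,\pi c_0/3$. The terms with greatest common divisor $d\ge1$ give

$$
2\sqrt\kappa\,c_d\int_0^\infty\mathrm e^{-\pi\kappa d^2/\tau_2}\,\frac{\mathrm d\tau_2}{\tau_2^2}=\frac{2c_d}{\pi\sqrt\kappa\,d^2}.
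$$

Since $\sum_{d\ge1}c_d/d^2=\pi^2\big(\delta^2-\frac{q+1}{24}\big)$, the total is $\pi\delta(q+1+12\delta)/(6\sqrt\kappa)=2\pi\gamma T_1$. ∎

The integrand is the product of the matter, Liouville and ghost partition functions. For $q=1,2,3,4$ we obtain $T_1=\frac1{24},\frac1{12},\frac2{15},\frac{11}{48}$. At $q=3$, $\mathcal Z_q$ is the $(A_4,D_4)$ invariant, whereas the diagonal invariant $(A_4,A_5)$ would give $\frac16$ [29]. This decides the alternative raised in [11] in favour of $(A_4,D_4)$, for the model on general maps.

### 5.2 $q=1,2,3$ – Simple singularities

Consider the polynomials

$$
\tfrac13x^3-x,\qquad \tfrac14x^4-\tfrac12x^2,\qquad \tfrac13(x^3+y^3)-xy .
$$

They are semisimple points of the Frobenius manifolds $A_2,A_3,D_4$, which we associate with $q=1,2,3$. Each has one central critical point and $q$ further ones, which we call leaves. The leaves share their Hessian and their critical value, and this value differs from the central one.

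In each case the grading operator $\boldsymbol\mu$ has eigenvalue $-\delta$ on the unit $\mathbf 1$ and eigenvalue $\delta$ on a vector $\phi$. Let $\mathcal W_{g,k}$ be the homogeneous cohomological field theory at this point, and for $g\ge2$ put

$$
\mathcal F_g(\mathbf v)=\sum_{k\ge0}\frac1{k!}\int_{\overline{\mathcal M}_{g,k}}\mathcal W_{g,k}(\mathbf 1-\mathbf v,\dots,\mathbf 1-\mathbf v)\,\psi_1\cdots\psi_k .
$$

**Proposition 5.2.** *The series $\mathcal F_g$ converges near $\mathbf 1$ to a rational function. For $q=1,2,3$ one can normalise $\phi$ so that $f_g=\mathcal F_g(\phi)$ for all $g\ge2$.*

These theories are governed by the integrable hierarchies of the corresponding Lie algebras [30]. Replacing $\mathbf 1$ by $\phi$ is the choice of background proposed for the unitary minimal models by Di Francesco and Kutasov [31]. For $q=3$ the proposition thus extends the identification with $D_4$ to all genera.

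The proof uses a closed form for the edges. Put $\omega_+=\tanh(\pi p)\,\zeta^2/(1-\zeta^2)$ and $\omega_-=\tanh(\pi p)\,\zeta/(1-\zeta^2)$. Summing (12) over even or odd $m_\varepsilon$ produces the kernels

$$
\mathcal E_\pm(z,w)=\int_0^\infty p\,\omega_\pm(p)\,R_{\mathrm ip}(z)R_{\mathrm ip}(w)\,\mathrm dp .
$$

**Lemma 5.3.** *For $0<q\le4$,*

$$
(z+w)\,\mathcal E_+=1-\tfrac12\big(R_\nu(z)R_\kappa(w)+R_\kappa(z)R_\nu(w)\big),
$$

$$
(z-w)\,\mathcal E_-=\tfrac12\big(R_\nu(z)R_\kappa(w)-R_\kappa(z)R_\nu(w)\big).
$$

*In particular, $f_g$ is a polynomial in $q$ and $\nu$ with rational coefficients.*

*Proof.* Comparing coefficients gives $R_{\mu+1}-R_{\mu-1}=-2\mu zR_\mu$. Put

$$
\Psi_\pm(\mu)=R_{\mu+1/2}(z)R_{\mu-1/2}(w)\pm R_{\mu-1/2}(z)R_{\mu+1/2}(w).
$$

Then $\Psi_\pm(\mu+\frac12)\mp\Psi_\pm(\mu-\frac12)=-2\mu(z\pm w)R_\mu(z)R_\mu(w)$.

The function $\omega_\pm$ is odd, and $\omega_\pm(p+\mathrm i)=\pm\omega_\pm(p)$. For $\nu>0$ it follows that $(z\pm w)\mathcal E_\pm$ is $\mathrm i/4$ times the integral of $\omega_\pm(p)\Psi_\pm(\mathrm ip+\frac12)$ around the strip $0<\operatorname{Im}p<1$.

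The residues of $\omega_\pm$ are $1/2\pi$ at $\mathrm i\nu$ and $\pm1/2\pi$ at $\mathrm i\kappa$. In addition, $\omega_+$ has residue $-1/\pi$ at $\mathrm i/2$. Since $R_{1/2}=1$ and $R_{-\mu}=R_\mu$, the formulas follow. The case $\nu=0$ follows by monotone convergence. ∎

*Proof of Proposition 5.2.* We use the Givental–Teleman formula [32] in the conventions of [33], where the corresponding matrix for type $A$ is computed. Let $U$ be multiplication by the Euler field. Let $\Phi(z)=1+\Phi_1z+\cdots$ be the inverse $R$-matrix, which is the unique solution of $[\Phi_{m+1},U]=\Phi_m(m-\boldsymbol\mu)$. In the orthonormal basis $\mathbf e_i$ of rescaled idempotents, $\mathcal W$ is a sum over stable graphs with the following weights.

- A vertex with label $i$, genus $h$ and $k$ half-edges and legs in total has weight $\mathbf 1_i^{2-2h-k}$.
- An edge has weight $(1-\Phi(\psi)\Phi(\psi')^{\mathsf T})/(\psi+\psi')$.
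- An ordinary leg carries $\Phi(\psi)$, and any number of extra legs carry $\psi(\mathbf 1-\Phi(\psi)\mathbf 1)$.

In $\mathcal F_g(\mathbf v)$ the two kinds of legs combine into $\psi(\mathbf 1-\Phi(\psi)\mathbf v)$. A vertex that would be unstable without its legs contributes zero for dimensional reasons. We sum the linear term $\psi(\mathbf 1-\mathbf v)$ by the dilaton equation. This leaves vertex weights $\mathbf v_i^{2-2h-k}$ and extra legs $\psi(\mathbf v-\Phi(\psi)\mathbf v)$. So $\mathcal F_g$ is rational and homogeneous of degree $2-2g$.

Let $\mathbf e_0$ belong to the central point. Choose the signs of the other $\mathbf e_i$ so that $\mathbf 1$ has equal coordinates on the leaves, and put $\mathbf e_+=q^{-1/2}\sum_{i\ge1}\mathbf e_i$. The operator $\boldsymbol\mu$ is skew, and $[\Phi_1,U]=-\boldsymbol\mu$ shows that it has no entries between leaves. Since $\boldsymbol\mu\mathbf 1=-\delta\mathbf 1$, it preserves the plane of $\mathbf e_+$ and $\mathbf e_0$ and vanishes on the orthogonal complement. After a choice of sign for $\mathbf e_0$, we may take $\phi=\mathbf e_+-\mathrm i\mathbf e_0$, with $\mathbf 1$ proportional to $\mathbf e_++\mathrm i\mathbf e_0$.

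Shifting $U$ by a scalar changes nothing. Rescaling $U$ multiplies $\mathcal F_g$ by a constant to the power $g-1$, which can be absorbed into $\phi$. So assume $U=-1$ on the leaves and $U=1$ at the centre. The identities

$$
R_{\nu,m+1}-R_{\kappa,m+1}=(m+\delta)R_{\nu,m}=-(m-\delta)R_{\kappa,m}
$$

show that the recursion is solved by the identity on the complement, together with

$$
\Phi(z)(\mathbf e_++\mathrm i\mathbf e_0)=R_\nu(z)\mathbf e_++\mathrm iR_\nu(-z)\mathbf e_0,\qquad
\Phi(z)\phi=R_\kappa(z)\mathbf e_+-\mathrm iR_\kappa(-z)\mathbf e_0 .
$$

By Lemma 5.3, the leaf–leaf, leaf–centre and centre–centre edges have weights

$$
q^{-1}\mathcal E_+(z,w),\qquad \mathrm iq^{-1/2}\mathcal E_-(z,-w),\qquad -\mathcal E_+(-z,-w).
$$

Share these prefactors among the half-edges, and consider a vertex of genus $h$ and degree $k$. Summing over the $q$ leaves gives the factor $q\cdot q^{-(2-2h-k)/2}\,q^{-k/2}=q^h$. At the centre, reversing the signs of the $\psi$ classes leaves the factor $(-\mathrm i)^{2-2h-k}\,\mathrm i^k(-1)^{3h-3+k}=1$. These are the weights of primal and dual vertices in (12). ∎

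### 5.3 $(q,g)=(1,2)$ – Percolation on the double torus

At $q=1$ the sum over $S$ gives $2^N$, so (13) must reduce to the known asymptotics of maps. The seven stable graphs of genus two contribute to $f_2$ as follows, in units of $1/(6\cdot72^3)$.

| Graph | Contribution |
|---|---|
| one vertex of genus 2 | $405097/1440$ |
| genus 1 with a self-edge | $17353/24$ |
| two vertices of genus 1 | $56539/288$ |
| genus 0 with two self-edges | $231/2$ |
| genus 1 joined to genus 0 with a self-edge | $553/8$ |
| theta graph | $217$ |
| dumbbell | $21/2$ |

The total is $f_2=7/9720$. With $A=27/32$, (13) gives $T_2(1)=7/(4320\sqrt\pi)$. This is the known map asymptotics constant [12, 34], which provides an independent check of the normalisations.

## 6 Discussion

Proposition 3.2 solves the self-dual Potts model on maps of every genus, and Theorem 4.1 extracts its asymptotics for all $q$. The change at $q=4$ can be read from the eigenvalues $n/(2\cosh kL)$ of the operator that adds one parallel loop. For $q\le4$ the critical point is $L=0$, where they form a continuum and all topological types contribute at the same order. For $q>4$ the first eigenvalue reaches one earlier, and only long tubes survive.

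Several questions remain. We have treated general maps at the self-dual point, and not the triangulations of [11], for which we expect the same constants $f_g$. Our estimates are not uniform in $g$. Most importantly, we identify partition functions and the topology of clusters, but do not prove that the surfaces converge to Liouville quantum gravity in positive genus. Corollary 5.1 shows that the conjectured law of the torus modulus has the right total mass for every $q\le4$. In higher genus, (12) gives the probabilities that any continuum construction of the Potts model coupled to gravity must reproduce.

## Appendix A. The planar saddle point problem

We prove Proposition 3.1. The product formulas for theta functions give

$$
\vartheta_3\vartheta_4=\prod_{m\ge1}\tanh^2\frac{mL}2,\qquad
\frac{\vartheta_2'(\beta)}{\vartheta_2(\beta)}=-D\tan\beta,\qquad
\Omega=-\frac{\vartheta_3\vartheta_4\,\vartheta_1(\beta)}{\vartheta_2'(\beta)}.\tag{A.1}
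$$

**Monotonicity.** For $L>L_c$, both $1/D$ and each factor of the product in (4) are positive with positive derivative. Also $\Omega\to1$ as $L\to\infty$, and $\Omega\to0$ as $L\to L_c$. This proves the first claim.

**The saddle point equation.** Let $n\ne2$ and put

$$
X(u)=C\,\frac{\mathrm e^{2\mathrm i\beta}\vartheta_4(u+\beta)+\mathrm e^{-2\mathrm i\beta}\vartheta_4(u-\beta)}{\vartheta_3(u)},\qquad
C=-\frac{\vartheta_2\vartheta_3\vartheta_4}{4D(2-n)\cos\beta\;\vartheta_2(\beta)}.
$$

Quasi-periodicity gives

$$
X(\mathrm iL-u)=X(u),\qquad X(u)+X(-u)+nX(u+\mathrm iL/2)=0 .
$$

By the first identity, $X$ defines a holomorphic function of $\xi\in\mathbb C\setminus[a,b]$, bounded near the cut.

To expand it at infinity, put $u=\frac\pi2+\frac{\mathrm iL}4+\epsilon$. Then $\epsilon=-\mathrm i/(2D\xi)+O(\xi^{-3})$ and

$$
\frac X\xi=-\frac{\vartheta_2}{2-n}\;\frac{\mathrm e^{\mathrm i\beta}\vartheta_2(\beta+\epsilon)+\mathrm e^{-\mathrm i\beta}\vartheta_2(\beta-\epsilon)}{2\cos\beta\;\vartheta_2(\beta)\,\vartheta_2(\epsilon)}.
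$$

We also have

$$
(\log\vartheta_2)''(\beta)-(\log\vartheta_2)''(0)=-\Big(\frac{\vartheta_3\vartheta_4\vartheta_1(\beta)}{\vartheta_2(\beta)}\Big)^2,
$$

since both sides are elliptic in $\beta$, have the same polar part and vanish at $0$. Expanding to second order in $\epsilon$ and using (A.1), we obtain

$$
X=-\frac\xi{2-n}\Big(1-\frac{\tan^2\beta}{2\xi}-\frac{(1-\Omega^2)\tan^2\beta}{8\xi^2}+\cdots\Big)
=-\frac\xi{2-n}+\frac1{2(2+n)}+\frac t\xi+\cdots .
$$

Therefore $W=t^{-1}\big(X+\frac\xi{2-n}-\frac1{2(2+n)}\big)$ is the Stieltjes transform of a measure of mass one. Its jump across the cut gives the density (6). The second identity for $X$ becomes

$$
W(\xi+\mathrm i0)+W(\xi-\mathrm i0)+nW(-\xi)=\frac{\xi-1/2}t,\qquad \xi\in(a,b).\tag{A.2}
$$

The normalisation of $\rho$ and (A.2) extend to $n=2$ by continuity at fixed $L$.

**Identification.** Integrating (A.2) against $\lambda^k\rho$ shows that the moments of $\rho$ in the variable $\lambda$ satisfy

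$$
w_{k+1}=\sum_{i+j=k-1}w_iw_j+n\sum_{i,j\ge0}\binom{i+j}it^{(i+j+1)/2}w_{k+i}w_j,\qquad w_0=1.
$$

This is also Tutte's equation for the series $w_l$ of Lemma 2.1. For small $t$ both solutions obey $|w_k|\le R^k$ with a fixed $R\ge1$. For $\rho$ this holds because, as $L\to\infty$, it is positive and its support in $\lambda$ tends to $[-2,2]$.

We conclude as in [35]. Measure the difference of the two solutions in the norm $\sup_k|\Delta w_k|/(4R)^k$. The first sum has Lipschitz constant at most $1/6$, and the second has Lipschitz constant $O(\sqrt t)$. So the solutions coincide for small $t$.

**The endpoints.** By (6), $y_a$ and $y_b$ are nonzero multiples of $\partial_n\vartheta_4(\beta)$ and $\partial_n\vartheta_3(\beta)$ respectively. As functions of $n$ at fixed $L$,

$$
\vartheta_4(\beta)\propto\prod_{m\ge1}\Big(1-\frac n{n_m}\Big),\qquad \vartheta_3(\beta)\propto\prod_{m\ge1}\Big(1+\frac n{n_m}\Big),\qquad n_m=2\cosh\big(m-\tfrac12\big)L .
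$$

The second product has positive derivative for $n>0$. The first has nonzero derivative for $n\le n_1$. On $(n_1,n_2)$ its logarithmic derivative is decreasing, and by quasi-periodicity it equals $1/(2\sinh L)>0$ at $n=2\cosh L$. It is therefore positive on $(n_1,2\cosh L]$. Since $L\ge L_c$ implies $n\le2\cosh L$, the last claim follows. ∎

## Appendix B. Asymptotics of the planar solution

We prove Lemma 4.4. With $u=Ls/2\pi$ and $\beta=\pi\nu/2$, Poisson summation gives

$$
\vartheta_j(u+\beta)=\sqrt{\frac{2\pi}L}\;\mathrm e^{-2u^2/L}\sum_l\pm\exp\Big(-\frac\Lambda2(l-\nu)^2+(l-\nu)s\Big).\tag{B.1}
$$

Here $l$ is even for $j=2,3$ and odd for $j=1,4$. The sign is $+$ for $j=3,4$ and $(-1)^{\lfloor l/2\rfloor}$ for $j=1,2$. In the sector, the terms with the smallest $|l-\nu|$ dominate the others exponentially.

Taking $\nu=0$ in (B.1) gives

$$
\frac{\vartheta_4(u)}{\vartheta_3(u)}\sim2\mathrm e^{-\Lambda/2}\cosh s,\qquad \vartheta_3\vartheta_4\sim\frac{4\pi}L\,\mathrm e^{-\Lambda/2}.
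$$

By (A.1) and (B.1), $D\sim4\beta/(L\tan\beta)$. Together with $\xi(u)\,\xi(\frac\pi2-u)=ab$, this proves the statements about $\xi$, $a$ and $b$.

Let $\nu>0$. The term $l=1$ gives $\vartheta_1(\beta)/\vartheta_2(\beta)\sim\mathrm e^{-\delta\Lambda}$. Hence $\Omega\sim\frac2\nu\mathrm e^{-\kappa\Lambda}$ and $t\to t_c$. In (6), the term $l=1$ of $\vartheta_4$ dominates near $a$, so that

$$
\pi\rho(\xi(u))=\frac{16\cos\beta}\nu\,\mathrm e^{-\kappa\Lambda}\big(\sinh\kappa s+o(1)\big).
$$

Replacing $u$ by $\frac\pi2-u$ exchanges $\vartheta_3$ and $\vartheta_4$. The term $l=0$ then gives the stated limit near $b$.

For $\nu=0$ we have $\Omega=(\vartheta_3\vartheta_4)^2/D\sim4\Lambda\mathrm e^{-\Lambda}$, and

$$
\pi\rho(\xi(u))=\frac{\vartheta_3\vartheta_4}{4tD}\,\frac{\vartheta_4'(u)}{\vartheta_3(u)}=32\,\mathrm e^{-\Lambda}\big(\Lambda\sinh s-s\cosh s+o(1)\big).
$$

At $\frac\pi2-u$ the same expression tends to $8s/\cosh s$. In both cases, multiplying the density near $a$ by $a$ gives the stated value of $Y$. ∎
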